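\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{emp}[thm]{}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\ov}{\overline}

\begin{document}

\title{Thue equations and the Mordell--Weil rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral binary form of degree $n\ge4$ without repeated factors, and let $h$ be a nonzero integer. Let $g$ and $r$ be the genus and the Mordell--Weil rank of the curve $F(x,y)=hz^n$. Lorenzini and Tucker showed that $F(x,y)=h$ has at most $2n^3-2n-3$ primitive solutions when $r<g$. We prove:

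\medskip\noindent{\bf Theorem.} {\it If $r\le Ag$, then $F(x,y)=h$ has at most $C(A)(r+1)$ rational solutions, where $C(A)$ depends only on $A$.}

\medskip
For primitive solutions and $(n-1)$-th power-free $h$, the linear bound persists up to $r\le n^{3-\varepsilon}$. We also give the explicit bound $4r+12n$ for the number of primitive solutions when $r<g$, repeated factors being allowed.
\end{abstract}

\maketitle

Let $F\in\Z[x,y]$ be a form of degree $n$, and let $h\ne0$ be an integer such that $hz^n-F(x,y)$ is absolutely irreducible. Write $X$ for the smooth projective model of the curve $F(x,y)=hz^n$, $g$ for its genus, $J$ for its jacobian, and $r$ for the rank of $J(\Q)$. Throughout, $g\ge2$. We say that $F$ is {\it separable} if it has no repeated linear factor over $\Qb$. In that case $n\ge4$ and $g=(n-1)(n-2)/2$. Let $N(F,h)$ be the number of solutions of $F(x,y)=h$ in coprime integers, and $N^*(F,h)$ the number of its solutions in rational numbers.

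Erd\H os, Stewart and Tijdeman asked whether $N(F,h)$ is bounded in terms of $n$ alone. For irreducible $F$, Bombieri and Schmidt \cite{BS} proved $N(F,h)\ll n^{1+w}$, where $w$ is the number of prime factors of $h$. Silverman \cite{Sil} obtained the bound $n^{2n^2}(8n^3)^r$ for separable $F$ and large $n$-th power-free $h$; see also Fujimori \cite{Fuj}. The following bounds are uniform in both $F$ and $h$.

\medskip\noindent{\bf Theorem} (Lorenzini--Tucker \cite{LT}). {\it If $r<g$, then $N(F,h)\le 2n^3-2n-3$.}

\medskip\noindent{\bf Theorem} (Katz--Rabinoff--Zureick-Brown \cite{KRZB}). {\it If $r\le g-3$, then $|X(\Q)|\le 84g^2-98g+28$.}

\medskip\noindent{\bf Theorem} (Yu--Yuan--Zhou \cite[1.2]{YYZ}). {\it A set of points of $X(\Qb)$ whose differences generate a subgroup of $J(\Qb)$ of rank $\rho$ has at most $10^{13}g^8(1+3g^{-1}\log g)^\rho$ elements.}

\medskip
The last two results hold for all curves, and the last one makes explicit the work of Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh}. Even for $r=0$, all three bounds grow at least like $n^3$ when $F$ is separable. Our main result removes the degree from the bound.

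\medskip\noindent{\bf Theorem \ref{main}.} {\it For each $A\ge1$ there is a constant $C(A)$ such that, if $F$ is separable and $r\le Ag$, then}
$$N(F,h)\le N^*(F,h)\le C(A)\,(r+1).$$

Thus the solutions need be neither primitive nor integral, and the rank may exceed the genus. For primitive solutions the rank may be much larger. Let $h_1$ be the largest integer with $h_1^{n-1}\mid h$.

\medskip\noindent{\bf Theorem \ref{wide}.} {\it If $F$ is separable, $0<\varepsilon<1$ and $r\le n^{3-\varepsilon}$, then}
$$N(F,h)\le C(\varepsilon)\,(r+1)\Big(1+\frac{\log\log 3h_1}{\log n}\Big).$$

We have not computed these constants. The next statement is explicit, and it improves the bound of Lorenzini and Tucker in every degree, for all $F$.

\medskip\noindent{\bf Theorem \ref{explicit}.} {\it If $r<g$, then $N(F,h)\le 4r+12n\le 2n^2+6n$.}

\medskip
Theorem \ref{main} is proved for an arbitrary set $S$ of solutions, with $r$ replaced by the dimension $\rho(S)$ of the span of $S$ in $J(\Q)\otimes\mathbb R$. In this form it is optimal up to the constant. Indeed $\rho(S)\le|S|$, and the equations $\prod_{i=1}^n(x-a_iy)+hy^n=h$ supply sets $S$ of every size up to $n$. We do not remove the hypothesis on the rank, and so we do not answer the question of Erd\H os, Stewart and Tijdeman.

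The proof shows that the solutions are close to orthogonal for the N\'eron--Tate pairing. For points of comparable height we use a form of Mumford's gap principle \cite{Mum} with no error term depending on the curve. As in \cite{LSW} and \cite{YYZ}, it rests on Green functions. We spread each point over the boundary of a disc, a device familiar from \cite{FRL}, and we use the monodromy of the cyclic cover $X\to\PP^1$ to show that this costs only a constant factor. An argument of Balla \cite{Bal} on spherical codes then gives a linear bound. For points of very different heights we prove an inequality of Vojta's type \cite{Voj} for several points. Its proof combines Faltings' approach to positivity on products \cite{Fal}, Yuan's construction of a small section \cite{Yu2}, and Bombieri's use of Roth's lemma \cite{Bom}.

Section 1 contains the proof of Theorem \ref{explicit} and is independent of the rest. Sections 2 and 3 establish the two height inequalities. The main theorem is deduced in Section 4, and Theorem \ref{wide} in Section 5.

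\section{Residue classes at a small prime}

Lorenzini and Tucker apply the method of Chabauty and Coleman at a prime $p>n$. Here we use any odd prime $p$, possibly dividing $n$. Let $\mathcal X/\Z_p$ be the minimal proper regular model of $X$, and $\mathcal X^{sm}$ its smooth locus.

\begin{emp}\label{facts} We recall two results.

a) (Stoll \cite[\S6]{Sto}, Katz--Zureick-Brown \cite[\S\S2, 4]{KZB}.) Suppose $r<g$ and $X(\Q)\ne\emptyset$. There are integers $n_Q\ge0$, for $Q\in\mathcal X^{sm}(\mathbb F_p)$, such that $\sum n_Q\le2r$ and at most $1+n_Q+\lfloor n_Q/(p-2)\rfloor$ points of $X(\Q)$ reduce to $Q$.

b) (Liu--Tong \cite{LiT}.) If $\mathcal U/\Z_p$ is smooth, every morphism $\mathcal U_{\Q_p}\to X_{\Q_p}$ extends to a morphism $\mathcal U\to\mathcal X^{sm}$.
\end{emp}

\begin{lem}\label{classes}
The primitive solutions of $F(x,y)=h$ have at most $2p(p-1)n$ distinct reductions in $\mathcal X^{sm}(\mathbb F_p)$.
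\end{lem}

\begin{proof}
One of $x,y$ is a $p$-adic unit. By symmetry it suffices to fix $\omega\in\Z_p$ with $\omega^{p-1}=1$ and to show that the solutions with $y=\omega(1+pw)$, $w\in\Z_p$, have at most $np$ reductions. Put
$$q(T)=\frac{\omega^nF(T,1)/h-1}{np}.$$
For such a solution, $q(x/y)=((1+pw)^{-n}-1)/np$ lies in $\Z_p$. Call a coset $t_0+p^k\Z_p\subset\Z_p$ admissible if $q(t_0+p^ku)\in\Z_p[u]$. Then $x/y$ lies in an admissible coset, hence in a maximal one.

There are at most $n$ maximal admissible cosets. Indeed, if $t_0+p^k\Z_p$ is one and $k\ge1$, then $q$ has a zero in the disc $|T-t_0|<|p|^{k-1}$ of $\mathbb C_p$. Otherwise $|q|$ would be constant on that disc, and $t_0+p^{k-1}\Z_p$ would be admissible. Discs attached to distinct maximal cosets are disjoint, and the claim follows.

The solutions with $x/y$ in a given admissible coset come from $\Z_p$-points of the affine scheme
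$$\mathcal U:\quad \frac{(1+pw)^n-1}{np}+(1+pw)^n\,q(t_0+p^ku)=0.$$
The first term is $\sum_{j\ge1}\binom{n-1}{j-1}p^{j-1}w^j/j$, which is congruent to $w$ modulo $p$. So the special fiber of $\mathcal U$ is an affine line, while its generic fiber is open in the smooth curve $F(x,y)=h$. Hence $\mathcal U$ is smooth and has $p$ points over $\mathbb F_p$. Now apply \ref{facts} b).
\end{proof}

\begin{thm}\label{explicit}
If $r<g$, then for every odd prime $p$,
$$N(F,h)\le 2p(p-1)n+2r\,\frac{p-1}{p-2}.$$
In particular $N(F,h)\le4r+12n\le2n^2+6n$, and $N(F,h)\le n^2+O(n^{5/3})$.
\end{thm}

\begin{proof}
Sum \ref{facts} a) over the classes of Lemma \ref{classes}. Then take $p=3$, or $p$ of size $n^{1/3}$, and use $2r\le 2g-2\le n^2-3n$.
\end{proof}

\section{Green functions on Thue curves}

From now on $F$ is separable, and $c,C$ denote positive absolute constants whose values may change. The projection $\pi:X\to\PP^1$ to $(x:y)$ is Galois with group $\mu_n$. It is totally ramified over the roots $\alpha_1,\dots,\alpha_n$ of $F$, and \'etale on $X^\circ=\{z\ne0\}$.

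We work over a number field $K$ containing all the data. Absolute values extend the usual ones on $\Q$, and $\sum_v$ is the sum over the places of $K$ with weights $[K_v:\Q_v]/[K:\Q]$. Heights and arithmetic intersection numbers are normalized accordingly, and $\Ht$ is the logarithmic Weil height. We use adelic $\Q$-line bundles \cite{Zha}, written additively.

Let $X_v$ be the Riemann surface or the Berkovich curve over $\mathbb C_v$ attached to $X$; see \cite{Thu} for potential theory on the latter. Potentials are normalized so that $-\log|f|_v$ is a potential of $\operatorname{div}f$. If $U$ is a continuous potential of a complex measure $\mu$ of mass zero, then $\int U\,d\bar\mu$ equals the Dirichlet integral $\cD(U)$. This is $\frac1{2\pi}\int|\nabla U|^2$ at an infinite place and $\int|U'|^2$ at a finite place, where an annulus $a<|u|<b$ has length $\log(b/a)$.

\begin{emp}{\bf Discs.}\label{discs}
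For $P\in X^\circ(\Qb)$, let $t=t_P$ be the coordinate on $\PP^1$ with values $\infty,0,1$ at $\pi(P),\alpha_1,\alpha_2$. Put
$$u=1/t,\qquad \beta_k=t(\alpha_k),\qquad d_v=\max_{k,l}|\beta_k-\beta_l|_v\ge1 .$$
The cover $\pi$ is obtained by extracting an $n$-th root of $f(u)=\prod_k(1-\beta_ku)$. For infinite $v$ let $R_v=4d_v$. For finite $v$ let $1/R_v$ be the radius of convergence of $f^{1/n}$ at $u=0$. Since the zeros of $f$ are simple, and by the binomial series, we then have $d_v\le R_v\le d_v/|n|_v^2$.

The cover splits over $|u|<1/R_v$. Let $D_v(P)\subset X_v$ be the sheet containing $P$. Let $\sigma_{P,v}$ be the uniform probability measure on its boundary circle or, for finite $v$, the unit mass at its boundary point. Define
$$H(P)=\sum_v\log d_v,\qquad E(P)=\sum_v\log R_v,$$
so that $1\le H(P)+1\le E(P)\le H(P)+3\log n$. By the product formula $E(P)=\sum_vE_v$, where
$$E_v=\frac1{n(n-1)}\sum_{k\ne l}\log\frac{R_v}{|\beta_k-\beta_l|_v}.$$
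We have $E_v\ge0$, and $E_v\ge1$ if $v$ is infinite.
\end{emp}

\begin{lem}\label{northcott}
If a coordinate $\tau$ on $\PP^1$ sends three of the roots to $0,1,\infty$, then $\Ht(\tau(P))\le H(P)$. The number of $P\in X^\circ(\Q)$ with $H(P)\le Y$ is bounded in terms of $Y$ only.
\end{lem}

\begin{proof}
The number $\tau(P)$ is a quotient of two differences $\beta_k-\beta_l$, which gives the first claim. Hence the cross-ratio of four distinct points $\pi(P)$, with $P$ rational and $H(P)\le Y$, is a rational number of height at most $4Y+2$. Three points and a cross-ratio determine the fourth point, and $\pi$ is at most two-to-one on $X^\circ(\Q)$.
\end{proof}

\begin{emp}{\bf Metrics.}\label{metrics}
We send $P\in X(\Qb)$ to the class $\hat P$ of $P-\frac1n\sum_{\zeta\in\mu_n}\zeta P$ in $J(\Qb)\otimes\mathbb R$. Let $\Delta\subset X^2$ be the diagonal and put
$$\Theta=\Delta-\tfrac1n(\pi\times\pi)^*\Delta_{\PP^1}.$$
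By the seesaw principle, $n^2\Theta$ is, up to sign, the pull-back of the Poincar\'e bundle under $(P,Q)\mapsto(n\hat P,n\hat Q)$. The canonical metrics give an adelic bundle $\ov\Theta$. We normalize the N\'eron--Tate pairing $\langle P,Q\rangle$ of $\hat P$ and $\hat Q$ so that the $\ov\Theta$-height of $(P,Q)$ is $-\langle P,Q\rangle$. Write $|P|^2=\langle P,P\rangle$ and $\cos(P,Q)=\langle P,Q\rangle/|P||Q|$.

The bundle $\ov\cN=-\ov\Theta|_\Delta$ on $X$ has degree $2g$ and height function $|P|^2$. For integers $a,b$, with subscripts denoting pull-backs from the factors,
\begin{equation}\label{nef}
a^2\ov\cN_1+b^2\ov\cN_2\pm2ab\,\ov\Theta\quad\text{is nef},
\end{equation}
since a multiple of it is pulled back from a canonically metrized symmetric ample bundle on $J$.

Let $G_v$ be the Green function of $\Theta$ at $v$. The metric is flat on the fibers, so $G_v(\cdot,y)$ is a potential of $y-\frac1n\sum\zeta y$, and similarly in the other variable. Thus $\sum_\zeta G_v(\zeta x,y)$ and $\sum_\zeta G_v(x,\zeta y)$ are harmonic in each variable, and equal to one and the same constant. These constants sum to zero over $v$, because $\sum_\zeta\langle\zeta P,Q\rangle=0$. We may therefore rescale the metrics to make them vanish. Then $G_v$ is symmetric, and $G_v(\zeta x,\zeta y)=G_v(x,y)$. Moreover $G_v$ is a positive semidefinite kernel: $\iint G_v\,d\mu\,d\bar\mu$ is the Dirichlet integral of $\int G_v(\cdot,y)\,d\mu(y)$.

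Next let $\omega_{kl}$ be the differential on $\PP^1$ whose only poles are simple ones at $\alpha_k,\alpha_l$, with residues $1,-1$. These generate $\Omega(\sum\alpha_k)\cong\mathcal O(n-2)$. Give this bundle the metric for which $\max_{k,l}\|\omega_{kl}\|_v=1$ at every point, and divide by $n-2$. We get a nef adelic bundle $\ov\cH$ of degree one on $\PP^1$, and the $\ov\cH$-height of $\pi(P)$ is $H(P)/(n-2)$. In a coordinate $t$ as in \ref{discs}, its Green function for the divisor $t=\infty$ is
\begin{equation}\label{phi}
\phi_v(t)=\frac1{n-2}\log\max_{k\ne l}\Big|(\beta_k-\beta_l)\prod_{j\ne k,l}(t-\beta_j)\Big|_v.
\end{equation}
Fix one such coordinate and put $\Gamma_v(t,t')=-\log|t-t'|_v+\phi_v(t)+\phi_v(t')$. The integral of $\Gamma_v(t,\cdot)$ against the curvature of $\ov\cH$ is a constant $c_v$. So $\Gamma_v-c_v$ is the normalized Green kernel of that measure, and is positive semidefinite. Letting $t\to\infty$ shows that $\sum_vc_v=\ov\cH{}^2$, which is nonnegative as $\ov\cH$ is nef.

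Finally, $\cG_v=G_v+\frac1n\Gamma_v\circ(\pi\times\pi)$ is a Green function for $\Delta$. The associated height is
\begin{equation}\label{hdelta}
\Ht_\Delta(P,Q)=\frac{H(P)+H(Q)}{n(n-2)}-\langle P,Q\rangle .
\end{equation}
By the above, the kernel
$$W(P,Q)=\sum_v\iint\cG_v\,d\sigma_{P,v}\,d\sigma_{Q,v}$$
is positive semidefinite on $X^\circ(\Qb)$. Almost all terms of the sum are zero.
\end{emp}

\begin{prop}\label{mumford}
There is a function $b$ on $X^\circ(\Qb)$, with $b(\zeta P)=b(P)\le E(P)/n(n-2)$, such that
\begin{align*}
|P|^2+W(P,P)&=E(P)+2b(P),\\
\langle P,Q\rangle+W(P,Q)&\le b(P)+b(Q)\qquad(P\ne Q).
\end{align*}
The inequality is an equality when $Q=\zeta P\ne P$.
\end{prop}

\begin{proof}
On $D_v(P)$, the generator $du$ gives for $\ov\cH$ the local potential
\begin{equation}\label{psi}
\psi_v(u)=\frac1{n-2}\log\max_{k,l}\Big|\frac{\beta_k-\beta_l}{(1-\beta_ku)(1-\beta_lu)}\Big|_v .
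\end{equation}
It is constant if $v$ is finite, and $|\psi_v(u)-\psi_v(0)|\le1/(n-2)$ if $v$ is infinite. Put
$$b_v(P)=\frac1n\Big(\int\psi_v\,d\sigma_{P,v}-\psi_v(0)\Big),\qquad b(P)=\frac{H(P)}{n(n-2)}+\sum_vb_v(P).$$
The function $\cG_v(\cdot,y)-\psi_v/n$ is superharmonic on $D_v(P)$, and harmonic if $y\notin D_v(P)$. Applying this in each variable gives
$$\iint\cG_v\,d\sigma_{P,v}\,d\sigma_{Q,v}\le\cG_v(P,Q)+b_v(P)+b_v(Q),$$
with equality if $Q=\zeta P\ne P$. Sum over $v$ and use \eqref{hdelta}.

On $D_v(P)^2$, the function $\cG_v(x,y)+\log|u(x)-u(y)|_v$ is the sum of $(\psi_v(x)+\psi_v(y))/n$ and a function harmonic in each variable. Its values at $(P,P)$ sum to $\Ht_\Delta(P,P)$. The double integral of $-\log|u(x)-u(y)|_v$ is $\log R_v$. This gives the first formula.
\end{proof}

To use this proposition we must know that $|P|^2$ accounts for a fixed proportion of $E(P)$. Fix $P$. For a nontrivial complex character $\chi$ of $\mu_n$ put
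$$W_{\chi,v}=\sum_\zeta\chi(\zeta)\iint\cG_v\,d\sigma_{P,v}\,d\sigma_{\zeta P,v}.$$
For $\theta\in\mathbb R$, write $\|e^{2\pi i\theta}\|$ for the distance from $\theta$ to $\Z$.

\begin{lem}\label{local}
We have $0\le W_{\chi,v}\le CE_v$. Moreover:

{\rm a)} If $v$ is finite, there is $\zeta_v\in\mu_n\setminus\{1\}$ such that $W_{\chi,v}=0$ whenever $\chi(\zeta_v)\ne1$.

{\rm b)} If $v$ is infinite, there is a step function $s\mapsto\zeta_s\in\mu_n\setminus\{1\}$, independent of $\chi$, such that
$$W_{\chi,v}\le C+4\Big(\int_{1/4}^{1/2}\|\chi(\zeta_s)\|^2\,ds\Big)^{-1}.$$
\end{lem}

\begin{proof}
Write $W=W_{\chi,v}$ and $\sigma=\sigma_{P,v}$. Let $\mu=\sum\chi(\zeta)\sigma_{\zeta P,v}$ and $U=\int G_v(\cdot,y)\,d\mu(y)$. Then $U$ is a potential of $\mu$, and $U(\zeta x)=\chi(\zeta)U(x)$. The contribution of $\Gamma_v$ to $W$ cancels, so $W=\int U\,d\sigma$ and $\cD(U)=nW$. In particular $W\ge0$. The function $w=|U|$ descends to $\PP^1$, where it vanishes at the roots and satisfies
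\begin{equation}\label{w}
\int w\,d\sigma\ge W,\qquad \cD(w)\le W.
\end{equation}

\smallskip\noindent{\it Finite places.} Let $\xi$ be the boundary point of $D_v(P)$. For a) it suffices to show that some $\zeta_v\ne1$ fixes $\xi$, for then $\chi(\zeta_v)\ne1$ forces $\mu=0$. If there is no such $\zeta_v$, the cover splits near $\pi(\xi)$, so $f$ has an analytic $n$-th root $\eta$ on an annulus $1/R_v<|u|<s_0$. This is impossible if $R_v=d_v$, since $f$ has between $1$ and $n-1$ zeros with $|u|\le1/d_v$. If $R_v>d_v$, we use Dwork's transfer argument. Choose $s$ with $1/R_v<s<\min(s_0,1/d_v)$. The quotient $\eta^{(j)}/(j!\,\eta)$ is a rational function with no pole in $|u|\le s$. It is bounded by $s^{-j}$ on $|u|=s$, hence at $u=0$. Its value there is the $j$-th Taylor coefficient of $f^{1/n}$, and this contradicts the definition of $R_v$.

Now consider the tree of discs joining $\pi(\xi)$ to the roots, and let $k$ be the number of $\beta_l$ in a variable disc of this tree. Where $k=1$ the cover is totally ramified, so $w=0$. Averaging over the $n$ paths to the roots, we get $W\le\int_{k\ge2}(k/n)|w'|$. By \eqref{w} and Cauchy--Schwarz,
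$$W\le\int_{k\ge2}\frac{k^2}{n^2}\le2\int\frac{k(k-1)}{n(n-1)}=2E_v.$$

\smallskip\noindent{\it Infinite places.} Rescale $t$ so that $d_v=1$. Then $\sigma$ is carried by $|t|=4$. For $1/4<s<1/2$, the circle $|t|=s$ encloses between $1$ and $n-1$ roots, so its monodromy $\zeta_s$ is nontrivial. By \eqref{w}, the mean of $w$ on this circle is at least $W-\sqrt{W\log16}$, which exceeds $W/2$ once $W\ge C$. Expanding a branch of $U$ in a twisted Fourier series on the circle, as in \cite{LW}, gives $\int|\partial U/\partial\varphi|^2d\varphi\ge\|\chi(\zeta_s)\|^2\int w^2d\varphi$. Hence
$$W=\frac{\cD(U)}n\ge\frac{W^2}4\int_{1/4}^{1/2}\|\chi(\zeta_s)\|^2\,\frac{ds}s,$$
which proves b).

It remains to show $W\le CE_v$. As $E_v\ge1$, we may assume $W\ge8$. Let $\Omega$ be a connected component of $\{w<W/2\}\subset\PP^1(\mathbb C)$ containing exactly one root. We claim that $U$ takes on $\pi^{-1}\Omega$ every value $z_0$ with $|z_0|<W/2$. Choose a smooth compact subdomain $\Omega'\subset\Omega$ whose interior contains $\Omega\cap\{w\le|z_0|\}$ and whose boundary avoids $\infty$. Write $U=\eta^aV$, where now $\eta^n=\prod(t-\beta_k)$, $n\nmid a$, and $V$ is a function of $t$. Along the boundary of $\pi^{-1}\Omega'$, the winding numbers of $\eta$ and $V$ are congruent to $1$ and $0$ modulo $n$. So $U$, and therefore $U-z_0$, has nonzero winding number. This proves the claim.

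The function $U$ is Lipschitz, and $|\nabla U|^2$ is at least twice the absolute value of its Jacobian. By the area formula, $\pi^{-1}\Omega$ contributes at least $W^2/4$ to $\cD(U)=nW$. So there are at most $4n/W\le n/2$ such components.

Thus at least $n/2$ of the roots $\beta_k$ are joined to another root by a polygonal path in $\{w<W/2\}$. Let $s_k$ be the distance from $\beta_k$ to the nearest other root. On such a path choose a probability measure $\nu_k$ for which $|t-\beta_k|$ is uniformly distributed in $[0,s_k/3]$. The logarithmic energy $I(\nu_k)$ is at most $\log(1/s_k)+C$. The mutual energy of $\nu_k$ and $\nu_l$ is at most $\log(3/|\beta_k-\beta_l|)$. All $|\beta_k-\beta_l|$ are at most $1$, so the average $\nu$ of the $\nu_k$ satisfies
$$I(\sigma-\nu)=I(\nu)+\log4\le 8E_v+C.$$
By \eqref{w} and Cauchy--Schwarz for the Dirichlet form,
$$\frac{W^2}4\le\Big(\int w\,d(\sigma-\nu)\Big)^2\le\cD(w)\,I(\sigma-\nu)\le W(8E_v+C).\qedhere$$
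\end{proof}

\begin{prop}\label{height}
For all $P\in X^\circ(\Qb)$ we have $cE(P)-C\le|P|^2\le E(P)$.
\end{prop}

\begin{proof}
Put $q_\chi=\sum_\zeta\chi(\zeta)\langle P,\zeta P\rangle$. The pairing is positive semidefinite and $\mu_n$-invariant, so $q_\chi\ge0$. Also $q_1=0$ and $\sum_\chi q_\chi=n|P|^2$. For $\chi\ne1$, Proposition \ref{mumford} gives
$$q_\chi=E(P)-\sum_vW_{\chi,v}.$$
The upper bound follows. If we set $W_{1,v}=E_v$, this formula and Lemma \ref{local} hold for $\chi=1$ too.

Let $y$ be a large number. Let $\Xi$ consist of the characters $\zeta\mapsto\zeta^a$ such that no prime $p\le y$ divides both $a$ and $n$. Then $|\Xi|\ge\vartheta n$, where $\vartheta=\prod_{p\le y}(1-1/p)$. Let $\zeta\ne1$. If $\zeta$ has order at most $y$, then $\|\chi(\zeta)\|\ge1/y$ for all $\chi\in\Xi$. Otherwise at most $3n/y$ characters have $\|\chi(\zeta)\|<1/y$. In either case, the proportion of $\chi\in\Xi$ with $\|\chi(\zeta)\|<1/y$ is at most $\epsilon=3/(y\vartheta)$.

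By Markov's inequality, the integral in Lemma \ref{local} b) is at least $1/8y^2$ for all but a proportion $2\epsilon$ of $\Xi$. So the mean of $W_{\chi,v}$ over $\Xi$ is at most $C\epsilon E_v$ for finite $v$, and at most $C\epsilon E_v+Cy^2$ for infinite $v$. By Mertens' theorem $\epsilon\to0$ as $y\to\infty$. Fix an absolute $y$ with $C\epsilon\le1/2$. Then the mean of $q_\chi$ over $\Xi$ is at least $E(P)/2-C$, and $|P|^2$ is at least $\vartheta$ times this mean.
\end{proof}

\section{Vojta's method for several points}

\begin{prop}\label{vojta}
For every $m\ge2$ there is an integer $B=B(m)$ with the following property. Let $n\ge B$, and let $P_0,\dots,P_m\in X^\circ(\Qb)$ satisfy
$$|P_1|^2\ge n^BE(P_0),\qquad |P_{i+1}|\ge n^B|P_i|\quad(1\le i<m).$$
Then, with $C$ independent of $m$,
$$\sum_{1\le i<j\le m}|\cos(P_i,P_j)|\le \frac{Cm^{3/2}}n.$$
\end{prop}

In this section $\kappa$ denotes constants depending only on $m$, and $B$ is taken large in terms of them. Put $E_0=E(P_0)$ and $t=t_{P_0}$. By \eqref{phi},
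\begin{equation}\label{compare}
\phi_v(t)\le\log^+|t|_v+\gamma_v\ \text{ with }\sum_v\gamma_v\le2E_0,
\end{equation}
and hence $H(Q)\le n\big(\Ht(t(Q))+2E_0\big)$ for $Q\in X^\circ(\Qb)$.

Let $T=|P_m|^2$ and $a_i=\lceil|P_m|/|P_i|\rceil$. Then $T\le a_i^2|P_i|^2\le4T$ and $a_i/a_{i+1}\ge n^B/2$. Choose signs $\epsilon_{ij}=\pm1$ with $\epsilon_{ij}\langle P_i,P_j\rangle\ge0$. We write $\ov\cH$ also for its pull-back to $X$, which has degree $n$. On $X^m$ define
$$\ov\cA=\sum_ia_i^2\,\ov\cH_i,\qquad \ov\cL(\delta)=\delta\ov\cA+\sum_{i<j}\epsilon_{ij}a_ia_j\ov\Theta_{ij}.$$
For nonempty $I\subset\{1,\dots,m\}$, define $\cA_I$ and $\cL_I(\delta)$ on $X^I$ by keeping only the indices in $I$. Numerically, they are the restrictions of $\cA$ and $\cL(\delta)$ to any fiber $X^I\times\{\text{point}\}$.

\begin{emp}{\bf The index.}\label{index}
The index of a power series with respect to weights $(e_i)$ is the least value of $\sum\nu_i/e_i$ over the exponents $\nu$ of its nonzero terms. Roth's lemma \cite[6.3.7]{BG} reads as follows. Let $\Phi\ne0$ be a polynomial over $\Qb$ in $k$ variables, with partial degrees at most $e_1,\dots,e_k$. Let $\xi\in\Qb{}^k$ and $0<\tau\le1/2$. If $e_{i+1}\le\tau e_i$ and $e_i\Ht(\xi_i)\ge\tau^{-1}(\Ht(\Phi)+4ke_1)$ for all $i$, then the index of $\Phi$ at $\xi$ is at most $2k\tau^{1/2^{k-1}}$.

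Let $0<\delta\le n^2$ be rational, let $l$ be a sufficiently divisible integer, and let $s\ne0$ be a section of $l\cL_I(\delta)$. Representing $\cH$ by the divisor $t=\infty$, we view $s$ as a rational function. Let $\Nm s$ be the product of its conjugates under $\mu_n^I$. The conjugates of $\Theta_{ij}$ sum to zero. Hence $\Nm s$ is a polynomial in the $t_i$, of partial degrees at most $e_i=n^{|I|}l\delta a_i^2$, and its zero divisor on $X^I$ contains that of the section $s$ where the $t_i$ are finite. Take $\tau=n^{-(m+6)2^{m-1}}$. If $Q\in(X^\circ)^I$ has finite coordinates $t(Q_i)$ and
\begin{equation}\label{roth}
e_i\Ht(t(Q_i))\ge\tau^{-1}\big(\Ht(\Nm s)+4m\max_j e_j\big)\qquad(i\in I),
\end{equation}
then Roth's lemma shows that {\it $s$ has index at most $n^{-3}$ at $Q$ with respect to the weights $(la_i^2)$.}
\end{emp}

Put $\delta_0=\lceil2\sqrt m\,\rceil$ and $\ov\cL=\ov\cL(\delta_0)$.

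\begin{lem}\label{big}
The bundle $\cL$ on $X^m$ is nef, and $\cL^m\ge\prod a_i^2$.
\end{lem}

\begin{proof}
Let $\delta\ge\delta_0$ and $k=|I|$. The class of $\Theta$ is the component of the diagonal in $H^1\otimes H^1$. So a monomial in the expansion of $\cL_I(\delta)^k$ vanishes unless each index occurs either in one factor $\cH_i$ or in two factors $\Theta_{ij}$. We have $\Theta^2=-2g$, and each longer cycle $\Theta_{12}\Theta_{23}\cdots\Theta_{j1}$ has degree $\pm2g$. As $g\le n^2/2$, the terms containing a longer cycle are of lower order in $n$, and
$$\frac{\cL_I(\delta)^k}{k!\prod_Ia_i^2}=\sum_j\frac{k!\,(-g)^j(n\delta)^{k-2j}}{2^jj!\,(k-2j)!}+O_m(\delta^kn^{k-1}).$$
The sum is $g^{k/2}\mathrm{He}_k(n\delta/\sqrt g)$, where the monic Hermite polynomial $\mathrm{He}_k$ has all its zeros in $[-2\sqrt k,2\sqrt k]$. It is therefore at least $(n\delta(1-1/\sqrt2))^k$. For large $n$ we get
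$$\cL_I(\delta)^k\ge(n\delta/4)^k\prod_Ia_i^2,\qquad \cL_I(\delta)^{k-1}\cdot\cA_I\le\kappa(n\delta)^k\prod_Ia_i^2,$$
the second inequality by the same expansion. By Siu's inequality \cite[2.2.15]{Laz}, a difference $D-D'$ of nef classes is big if $D^k>kD^{k-1}\cdot D'$. So there is an integer $q\ge 2$, depending only on $m$, such that $\cL_I(\delta-2/q)$ is big whenever $\cL_I(\delta)$ is nef.

By \eqref{nef}, $\cL(mn)$ is nef. It now suffices to show that if $\cL(\delta)$ is nef and $\delta_0\le\delta\le mn$, then $\cL(\delta-1/q)$ is nef. Let $Z\subset X^m$ be an irreducible curve over $\Qb$, and let $I$ be the set of coordinates that are not constant on $Z$. We view $Z$ in $X^I$ and choose a section $s\ne0$ of some $l\cL_I(\delta-2/q)$. Points of $Z$ of large height satisfy \eqref{roth}, so $s$ has index at most $n^{-3}$ at the generic point of $Z$. A derivative $\partial^\nu s$ realizing this index restricts on $Z$ to a nonzero regular section of $l\cL_I(\delta-2/q)+\sum\nu_i\Omega_{X,i}$, since all lower derivatives vanish on $Z$. Now $\Omega_X=(n-3)\cH$ and $\nu_i\le n^{-3}la_i^2$. Hence $\cL(\delta-2/q+n^{-2})\cdot Z\ge0$, and $n^{-2}\le1/q$ for large $n$.
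\end{proof}

Write $\|s\|_v$ for the supremum norm of a section $s$ at $v$.

\begin{lem}\label{small}
For some $l\ge1$ there is a section $s\ne0$ of $l\cL$ with $\sum_v\log\|s\|_v\le l\,n^\kappa E_0a_1^2$.
\end{lem}

\begin{proof}
Let $\ov\cE,\ov\cB$ be nef on $X^m$. Yuan's inequality (\cite[Theorem 2.2]{Yu1}; see \cite[\S2]{Yu2} for the nef case) states that
$$\hat\chi\big(l(\ov\cE-\ov\cB)\big)\ge\big(\ov\cE{}^{m+1}-(m+1)\ov\cE{}^m\cdot\ov\cB\big)\frac{l^{m+1}}{(m+1)!}+o(l^{m+1}).$$
If $\ov\cE-\ov\cB=\ov\cL$, Lemma \ref{big} and Minkowski's theorem then give, for some $l$, a section $s\ne0$ with
$$\sum_v\log\|s\|_v\le l\big(1+\ov\cE{}^m\cdot\ov\cB/\cL^m\big).$$
This conclusion passes from model metrics to adelic ones by uniform approximation. We take $\ov\cB=\ov\cB_-$ and $\ov\cE=\sum a_i^2\ov\cM_i$, where
$$\ov\cM=\delta_0\ov\cH+\tfrac{m-1}2\ov\cN,\qquad
\ov\cB_\pm=\sum_{i<j}\big(\tfrac12a_i^2\ov\cN_i+\tfrac12a_j^2\ov\cN_j\pm\epsilon_{ij}a_ia_j\ov\Theta_{ij}\big).$$
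These are nef by \eqref{nef}, and so is $2\ov\cE-\ov\cB_-=2\delta_0\ov\cA+\ov\cB_+$. Therefore
$$\ov\cE{}^m\cdot\ov\cB_-\le2\ov\cE{}^{m+1}=(m+1)!\;\ov\cM{}^2(\deg\cM)^{m-1}\prod a_i^2\,\sum a_i^2.$$
By Zhang's inequality \cite[1.10]{Zha}, $\ov\cM{}^2\le2e\deg\cM$ if infinitely many points have $\ov\cM$-height at most $e$. If $Q\in X^\circ$ and $t(Q)$ is a root of unity, then $H(Q)\le2nE_0$ by \eqref{compare}, and $|Q|^2\le4nE_0$ by Proposition \ref{height}. So $\ov\cM{}^2\le n^\kappa E_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vojta}]
Let $s$ be as in Lemma \ref{small}, with $l$ sufficiently divisible, and let $\mathbf P=(P_1,\dots,P_m)$. The conjugates of $G_v$ sum to zero, so
$$\log|\Nm s|_v\le n^m\log\|s\|_v+\sum_ie_i\phi_v(t_i).$$
Cauchy's inequality on the unit polydisc and \eqref{compare} give $\Ht(\Nm s)\le n^\kappa E_0e_1$. On the other hand $t(P_i)\ne\infty$, as $E(P_i)>E_0$. By \eqref{compare} and Proposition \ref{height}, $\Ht(t(P_i))\ge|P_i|^2/2n$. Hence
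$$e_i\Ht(t(P_i))\ge e_1|P_1|^2/8n\ge n^{B-1}E_0e_1/8,$$
and \eqref{roth} holds at $\mathbf P$. Expand $s$ at $\mathbf P$ in the parameters $u_i=1/t_{P_i}$. A nonzero term of least weight has an exponent $\nu$ with $\sum\nu_i/la_i^2\le n^{-3}$. Its coefficient $s_\nu$ is a well-defined nonzero element of the fiber of $l\cL$ at $\mathbf P$.

We claim that on the polydisc $\prod D_v(P_i)$, the bundle $l\cL$ has a generator whose log-norm is constant if $v$ is finite, and varies by at most $\kappa la_1^2$ if $v$ is infinite. For the terms $\ov\cH_i$ this follows from \eqref{psi}. Consider $\ov\Theta_{ij}$.

If $v$ is finite, it is enough to treat $\Delta$ with the Green function $\cG_v$. The discs $D_v(P_i)$ and $D_v(P_j)$ are disjoint or nested. On their product, $\Delta$ has the equation $1$ or $u(x)-u(y)$, where $u$ is the parameter of the larger disc. The log-norm of the corresponding generator is harmonic in each variable on a disc, hence constant.

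If $v$ is infinite, the disc $|u_i|<1/d_v$, four times as large as $D_v(P_i)$, embeds in $X_v$. By the mean value inequality, $|\int_{P_i}^x\omega|\le C$ on $D_v(P_i)$ for every holomorphic form $\omega$ of $L^2$-norm one. So the Abel--Jacobi image of $D_v(P_i)$ lifts to a set of diameter at most $C$ for the Riemann form of $J$. The curvature of the canonical metric is translation invariant and given by that form. Hence $\ov\Theta_{ij}$ has a generator with log-norm bounded by $C$. This proves the claim.

Cauchy's inequality on these polydiscs now gives
\begin{align*}
-l\,\Ht_{\ov\cL}(\mathbf P)=\sum_v\log\|s_\nu\|_v
&\le\sum_v\log\|s\|_v+\sum_i\nu_iE(P_i)+\kappa la_1^2.
\end{align*}
By Proposition \ref{height}, $a_i^2E(P_i)\le CT$. Also $E_0a_1^2\le4n^{-B}T$. So the right side is at most $lT/n$. Finally,
\begin{align*}
\Ht_{\ov\cL}(\mathbf P)&=\delta_0\sum_i\frac{a_i^2H(P_i)}{n-2}-\sum_{i<j}a_ia_j|\langle P_i,P_j\rangle|\\
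&\le\frac{Cm^{3/2}T}n-T\sum_{i<j}|\cos(P_i,P_j)|,
\end{align*}
and the proposition follows.
\end{proof}

\section{Counting rational solutions}

Call $P\in X^\circ(\Q)$ {\it ordinary} if $|P|^2\ge c_0E(P)$, where $c_0$ is half the constant $c$ of Proposition \ref{height}. By that proposition and Lemma \ref{northcott}, at most $C$ rational solutions are not ordinary. For a set $S$ of solutions, let $\rho(S)$ be the dimension of the span of the $\hat P$, $P\in S$. If $S$ is finite and its points are ordinary, put $\Sigma(S)=\sum_{P,Q\in S}\cos^2(P,Q)$. Cauchy--Schwarz for the eigenvalues of the matrix of cosines gives
\begin{equation}\label{trace}
|S|^2\le\rho(S)\,\Sigma(S).
\end{equation}
The idea of the next lemma is due to Balla \cite{Bal}.

\begin{lem}\label{codes}
Let $x_1,\dots,x_k$ be vectors of length at most $1$ in a Euclidean space, with $x_i\cdot x_j\le\alpha$ for $i\ne j$, where $0\le\alpha\le1$. Then $\sum_j(x_i\cdot x_j)^2\le11(1+\alpha^3k^2)$ for at least $k/2$ indices $i$.
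\end{lem}

\begin{proof}
Put $c_{ij}=\max(0,-x_i\cdot x_j)$, $S_i=\sum_jc_{ij}$ and $T_i=\sum_jc_{ij}^2$. From $|\sum x_i|^2\ge0$ we get $\sum S_i\le k+\alpha k^2$. So $S_i\le2(1+\alpha k)$ for at least $k/2$ indices. Also
$$0\le\Big|x_i+\sum_jc_{ij}x_j\Big|^2\le1-T_i+\alpha S_i^2.$$
For those indices, $\sum_j(x_i\cdot x_j)^2\le1+\alpha^2k+T_i\le2+\alpha^2k+4\alpha(1+\alpha k)^2$, which gives the bound.
\end{proof}

For $1<\lambda\le n$, a {\it $\lambda$-block} is a finite set of ordinary points with $\lambda^j\le|P|<\lambda^{j+1}$ for one integer $j$.

\begin{prop}\label{block}
There is an absolute $c_1>0$ with the following property. If $S$ is a $\lambda$-block and $\rho(S)\le c_1(n^2/\lambda)^{3/2}$, then $|S|\le C\rho(S)$, and $S$ has a subset $S'$ with $|S'|\ge|S|/2$ and $\Sigma(S')\le C|S'|$.
\end{prop}

\begin{proof}
Let $M=(n^2/\lambda)^{3/2}\ge1$, and suppose first that $|S|\le2M$. The matrix with entries
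$$\frac{c_0}2\cdot\frac{\langle P,Q\rangle+W(P,Q)}{|P||Q|}\qquad(P,Q\in S)$$
is positive semidefinite. By Proposition \ref{mumford}, its diagonal entries are at most $1$ and its other entries are at most $\alpha=2\lambda/n^2$. As $\alpha^3|S|^2\le32$, Lemma \ref{codes} gives a subset $S'$ with $|S'|\ge|S|/2$ on which the squares of the entries sum to at most $C|S'|$. For positive semidefinite matrices $Y,Z$ we have $\operatorname{tr}Y^2\le\operatorname{tr}(Y+Z)^2$. So we may drop $W$ and conclude that $\Sigma(S')\le C|S'|$. By \eqref{trace}, $|S|\le2C\rho(S)$.

Take $c_1=1/2C$. Then every subset of $S$ with at most $2M$ elements has at most $M$ elements. So the assumption $|S|\le 2M$ always holds.
\end{proof}

\begin{thm}\label{main}
For each $A\ge1$ there is a constant $C(A)$ with the following property. Let $F$ be separable of degree $n\ge4$, and let $S$ be a set of rational solutions of $F(x,y)=h$ with $\rho(S)\le Ag$. Then
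$$|S|\le C(A)\,(\rho(S)+1).$$
In particular, if $r\le Ag$, then $N^*(F,h)\le C(A)(r+1)$.
\end{thm}

\begin{proof}
Write $\rho=\rho(S)$. Let $m$ be large in terms of $A$, and put $B=\max(B(2),B(m))$. If $n$ is bounded in terms of $A$, so is $\rho$, and the theorem of Yu, Yuan and Zhou quoted in the introduction bounds $|S|$. So we assume that $n$ is large. We may also assume that $S$ is finite and nonempty, and that its points are ordinary.

Split $S$ into $\lambda$-blocks with $\lambda=n^{1/2}$. Since $\rho\le An^2\le c_1n^{9/4}$, Proposition \ref{block} applies to each block. Choose $P_0\in S$ with $E(P_0)$ minimal. Then $|P|^2\ge c_0E(P_0)$ on $S$. So the points with $|P|^2<n^BE(P_0)$ lie in at most $B+2$ blocks, and there are at most $CB\rho$ of them.

Discard these points, and replace each remaining block by the subset given by Proposition \ref{block}. This loses at most half of the remaining points. Sort the blocks into $2B+1$ classes according to $j$ modulo $2B+1$. Let $S''$ be the union of the blocks in one class, and $k=|S''|$. It suffices to show that $k\le Cm^3\rho$.

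For $P,Q\in S''$ put $\gamma(P,Q)=|\cos(P,Q)|$ if $P$ and $Q$ lie in different blocks, and $\gamma(P,Q)=0$ otherwise. The norms of points in different blocks differ by a factor at least $n^B$. So Proposition \ref{vojta} for two points gives $\gamma\le C/n$.

Pick $m$ points of $S''$ independently and uniformly. Each block has at most $C\rho$ points. Hence, if $k\ge Cm^3\rho$, the chosen points lie in distinct blocks with probability at least $1-1/m$. Proposition \ref{vojta} then shows that the mean $\bar\gamma$ of $\gamma$ satisfies
$$\binom m2\bar\gamma\le\frac{Cm^{3/2}}n+\frac1m\binom m2\frac Cn .$$
Thus $\bar\gamma\le C/(n\sqrt m)$, and the mean of $\gamma^2$ is at most $C/(n^2\sqrt m)$. By \eqref{trace},
$$k^2\le\rho\,\Sigma(S'')\le C\rho k+\frac{C\rho k^2}{n^2\sqrt m}\le C\rho k+\frac{CA}{\sqrt m}\,k^2.$$
Here $C$ is absolute, so we may choose $m$ at the outset with $CA/\sqrt m\le1/2$. Then $k\le2C\rho$.
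\end{proof}

\section{A refinement for primitive solutions}

Proposition \ref{block} allows ranks almost as large as $n^3$. The restriction $\rho\le Ag$ was needed only to compare different blocks. For primitive solutions we can instead bound the number of blocks, using the quantitative Roth theorem \cite[Theorem 1.1]{Eve}: if $\theta$ is real algebraic of degree $d\ge2$, then at most $2^{25}\log(2d)\log\log(2d)$ rational numbers $\xi$ satisfy $\Ht(\xi)\ge\max(\Ht(\theta),\log2)$ and $|\xi-\theta|\le e^{-3\Ht(\xi)}$.

\begin{thm}\label{wide}
Let $F$ be separable of degree $n\ge4$, let $0<\varepsilon<1$, and let $h_1$ be the largest integer with $h_1^{n-1}\mid h$. If $r\le n^{3-\varepsilon}$, then
$$N(F,h)\le C(\varepsilon)\,(r+1)\Big(1+\frac{\log\log3h_1}{\log n}\Big).$$
In particular $N(F,h)\ll_\varepsilon r+1$ if $h$ is $(n-1)$-th power-free.
\end{thm}

\begin{proof}
By Theorem \ref{main} we may assume that $r\ge n^2$ and that $n$ is large in terms of $\varepsilon$. With $\lambda=n^{\varepsilon/2}$, each $\lambda$-block has at most $Cr$ elements, by Proposition \ref{block}. It suffices to count the ordinary primitive solutions, and we may assume there are at least three. Among them let $P_1$ minimize $E$, and let $P_2$ minimize $E$ subject to $P_2\ne\pm P_1$. Put $E_0=E(P_2)$. Viewing $P_1,P_2$ in $\Z^2$, write
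$$F(xP_1+yP_2)=h\prod_k(x-\theta_ky),\qquad\prod_k\theta_k=\pm1.$$
The quotient $\theta_k/\theta_l$ is a cross-ratio of $\pi(P_1),\pi(P_2),\alpha_k,\alpha_l$. So it has the form $\tau(P_1)/\tau(P_2)$ with $\tau$ as in Lemma \ref{northcott}, and its height is at most $2E_0$. Since $\theta_k^n=\pm\prod_l\theta_k/\theta_l$, we get $\Ht(\theta_k)\le2E_0$ and $\Ht(\theta_k-\theta_l)\le5E_0$.

We next bound $D=|\det(P_1,P_2)|$. As $P_1$ is primitive, $\Z^2$ has a basis $P_1,(bP_1+P_2)/D$ with $b\in\Z$. So $h\prod(x+(b-\theta_k)y/D)$ has integer coefficients. Extend the valuation $v_p$ to $\Qb$ and put $s_p=\max(0,\max_{k\ne l}v_p(\theta_k-\theta_l))$. Then $v_p(b-\theta_k)\le s_p$ for all $k$ with at most one exception, and Gauss's lemma gives
$$(n-1)(v_p(D)-s_p)\le v_p(h)\le(n-1)v_p(h_1)+n-2.$$
As $v_p(D)-v_p(h_1)$ is an integer, it follows that $v_p(D)-v_p(h_1)\le(n-1)s_p$. Moreover $\sum_ps_p\log p\le\sum_{k<l}\Ht(\theta_k-\theta_l)$. Hence $\log D\le3Y$, where $Y=\log h_1+n^3E_0$.

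A primitive solution $P\ne\pm P_1$ can be written $(xP_1+yP_2)/D$, with integers $x$ and $y\ne0$ satisfying $\prod(x-\theta_ky)=D^n$. Let $\theta_k$ be the root closest to $\xi=x/y$. By Liouville's inequality, all $|\theta_l|$ and $|\theta_k-\theta_l|^{-1}$ are at most $\exp(5n^2E_0)$. Since $|x-\theta_ky|\le D$, we have $\Ht(\xi)\le\log|y|+CY$. Since $|\xi-\theta_l|\ge|\theta_k-\theta_l|/2$, we obtain
$$0<|\xi-\theta_k|\le\exp(-n\Ht(\xi)+CnY).$$
Suppose $\Ht(\xi)\ge C'Y$, for a large absolute constant $C'$. Then the right side is at most $e^{-3\Ht(\xi)}$, and $\theta_k$ must be real and irrational. By the quantitative Roth theorem there are at most $Cn\log^2n\le Cr$ such solutions.

For the other solutions, $H(P)\le\sum_l\Ht(\xi-\theta_l)+\log2\le CnY$. By Proposition \ref{height},
$$c_0E_0\le|P|^2\le Cn^4E_0\log3h_1.$$
These points lie in at most $C\varepsilon^{-1}(1+\log\log(3h_1)/\log n)$ blocks, and the theorem follows.
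\end{proof}

\end{document}
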